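\documentclass{amsart}
\usepackage{amssymb, amsmath, enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\gen}{\operatorname{gen}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\Af}{{\mathbb A}_{\mathrm{fin}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\fo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The number of exceptions of a ternary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An exception of a positive definite ternary quadratic form is an integer that it represents locally but not globally. We show that, apart from the usual anisotropic and spinor families, all the forms in a genus of level $N$ together have $O(N^{4+\eps})$ exceptions. For squarefree discriminant $D$ and integers prime to $D$, every form has $O(D^{3+\eps})$ exceptions, almost every form has $O(D^{2+\eps})$, and the mean number of exceptions common to two forms in a genus is $D^{1+o(1)}$. The last exponent is optimal, and all results are unconditional. As an application, if $d$ has at least three prime factors, then a single ternary form represents the whole of almost every reduced arithmetic progression modulo $d$.
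\end{abstract}

\maketitle

\section{Introduction}

All quadratic forms below are positive definite and have coprime integer coefficients. A positive integer is an \textit{exception} of a form if it is represented by the genus but not by the form itself. The forms without exceptions are called \textit{regular}. Jagy, Kaplansky and Schiemann \cite{JKS} reduced the regular ternary forms to a list of 913. After the work of Oh \cite{O1}, 14 of these are known to be regular only under the Generalized Riemann Hypothesis \cite{L}.

Put $S_{d,a}=\{dn+a:n\in\z_{\ge0}\}$. A form is \textit{$S_{d,a}$-regular} if its genus represents an element of $S_{d,a}$ and none of its exceptions lies in $S_{d,a}$. Oh \cite{O2} proved that each progression admits only finitely many such ternary forms. Kim \cite{K} classified the diagonal ones for $S_{2,1}$, up to six candidates. Hejda and Kala \cite{HK} conjectured that for a large prime $p$ no diagonal ternary form represents the whole of a progression $S_{p,a}$ with $0<a<p$.

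Behind these problems lies the question of how many exceptions a ternary form of discriminant $D$ has. Watson \cite{Wat} showed that there are at least $D^{1-\eps}$ when $D$ is large. Duke and Schulze-Pillot \cite{DS} showed that there are only finitely many, once high powers of anisotropic primes and the spinor exceptional square classes are set aside. As far as we know, the upper bounds available so far all come from bounds for the largest exception. Duke \cite{Du} proved that squarefree exceptions are $O(D^{337})$, and stronger uniform estimates were obtained by Blomer \cite{Bl} and Waibel \cite{Wai}. For the forms of level $4p$ attached to supersingular elliptic curves, Liu, Masri and Young \cite{LMY} obtained the threshold $p^{18+\eps}$, whereas the Lindel\"of hypothesis gives $p^{4+\eps}$.

In this article we prove unconditional bounds of Lindel\"of strength for the \textit{number} of exceptions. Consider a ternary genus of level $N$ with $h$ classes, and let $\nu(n)$ be the number of classes that do not represent $n$. Our main result, Theorem \ref{thmmain}, gives
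$$
\sum_{n}\nu(n)^2\ll h^2N^{2+\eps},
$$
where $n$ runs over all locally represented integers outside the two families just mentioned. There is no restriction on the genus or on the size of $n$. When $D$ is squarefree, we determine the exact exponent (Theorem \ref{thmsquarefree}):
$$
\sum_{(n,D)=1}\nu(n)^2=h^2D^{1+o(1)}.
$$
Hence, among the integers prime to $D$, the whole genus has $O(D^{3+\eps})$ exceptions, and a typical form has $O(D^{2+\eps})$. Theorem \ref{thmap} applies this to $S_{d,a}$-regularity. Our estimates do not decide the regularity of the individual candidates in \cite{JKS} and \cite{K}. For a single form they also do not reach the exponent $1$ of Watson's lower bound.

The proof bounds $\nu(n)$ by a variance, which Waldspurger's formula turns into a sum of central $L$-values. This strategy is well known; see \cite{EMV}, \cite{HR} and \cite{LMY}. We carry it out for an arbitrary genus and estimate the resulting sum in mean square over $n$. Heath-Brown's quadratic large sieve \cite{HB} is known to control the second moment of the twists of one newform (see \cite{SY}). The key point, Proposition \ref{propmean}, is that the bound it gives for one newform holds without loss for every normalized linear combination of newforms.

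We use the language of lattices as in \cite{OM}. Throughout, $L$ is a positive definite ternary $\z$-lattice on a quadratic space $(V,Q)$, with $\mathfrak n(L)=\z$ and Gram matrix $M_L$. We call $D=4\det M_L$ its \textit{discriminant}. Its \textit{level} $N$ is the least positive integer for which $N(2M_L)^{-1}$ is integral with even diagonal. Thus $N\mid 4D$ and $2D\mid N^3$. The class number of $L$ is $h$. A positive integer $n$ is \textit{admissible} if
\begin{enumerate}[(i)]
\item $n$ is represented by $\gen(L)$;
\item $\ord_pn\le\ord_pN$ for every prime $p$ at which $L$ is anisotropic;
\item $\gen(L)$ is a single spinor genus, or the squarefree part of $n$ does not divide $D$.
\end{enumerate}
Conditions like (ii) and (iii) are needed for the set of exceptions to be finite. The letter $\eps$ denotes an arbitrarily small positive number, not necessarily the same at each occurrence. Implied constants depend at most on $\eps$. All $L$-functions are primitive, have no archimedean factor, and have center $\frac12$.

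\section{The genus and its quaternion algebra}

For the facts on quaternion orders used here, see \cite{V}. Let $B$ and $\cO$ be the even Clifford algebras of $V$ and $L$. Then $B$ is a definite quaternion algebra whose ramified primes are the anisotropic primes of $L$, and $\cO$ is an order of reduced discriminant $D$. If $x_1,x_2,x_3$ is a basis of $L$, then
$$
\omega=x_1x_2x_3-x_3x_2x_1
$$
is central in the full Clifford algebra and $\omega^2=-D$. The map $v\mapsto v\omega$ identifies $V$ with $B^0$, where the superscript denotes the elements of trace zero. We have $\nrd(v\omega)=DQ(v)$ and $L\omega\subset\cO$.

Conjugation identifies $G=SO(V)$ with $B^\times$ modulo its center. The stabilizer $K_p$ of $L_p$ in $G(\q_p)$ contains the image of $\cO_p^\times$. With $K=\prod_pK_p$, the classes in $\gen(L)$ are the points of
$$
X=G(\q)\backslash G(\Af)/K.
$$
The invariant probability measure induces a measure $\mu$ on $X$, and the mass of a class $L'$ is proportional to $|SO(L')|^{-1}$. Since $|SO(L')|\le24$, every class has mass at least $1/(24h)$.

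\begin{lem}\label{lemorder}
There is an order $R\subset B$ such that $R_p^\times$ maps into $K_p$ for every $p$, the reduced discriminant of $R$ divides $32N$, and the level of its norm form divides $16N$.
\end{lem}

\begin{proof}
Fix $p$. There is a sublattice $L'\subset L_p$ with an orthogonal basis $e_1,e_2,e_3$ whose values $a_i=Q(e_i)$ satisfy
$$
0=\ord_pa_1\le\ord_pa_2\le\ord_pa_3\le\ord_pN.
$$
For odd $p$ we take $L'=L_p$. For $p=2$ we can take $[L_2:L']\le2$, because $xy$ and $x^2+xy+y^2$ contain $\langle1,-1\rangle$ and $\langle1,3\rangle$, respectively, with index two.

Put $i=e_1e_2$ and $j=e_2e_3/a_2$. Then
$$
i^2=-a_1a_2,\qquad j^2=-a_3/a_2,\qquad ij=-ji=e_1e_3.
$$
So $1,i,j,ij$ span a $\z_p$-order $R'$ with reduced discriminant $4a_1a_3$ and norm form $\langle1,a_1a_2,a_3/a_2,a_1a_3\rangle$. The ideal $J=jR'=R'j$ is two-sided, and $J^0$ is spanned by $j$, $ij$ and $j^2i$. Multiplying $e_1,e_2,e_3$ by the central element $e_1e_2e_3$ gives $a_1a_2j$, $-a_2ij$ and $-a_2j^2i$. Hence $L'e_1e_2e_3=a_2J^0$, and the units of $R'$ stabilize $L'$.

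For odd $p$ put $R_p=R'$. For $p=2$ put $R_2=\z_2+2R'$, which has reduced discriminant $32a_3$ and a norm form of level $16a_3$, up to units. Its unit group $1+2R'$ acts trivially on $J^0/2J^0$, hence on $\frac12L'/L'$, and therefore stabilizes $L_2$. Since $R_p=\cO_p$ for $p\nmid2D$, these local orders define an order $R$ with the required properties.
\end{proof}

Put $M=16N$. Let $\cF$ be the set of newforms of weight two and trivial character whose level divides $M$. We write the $m$-th coefficient of a newform $f$ as $\sqrt m\,\lambda_f(m)$, so that $\lambda_f(m)\ll m^\eps$.

The space $L^2(X,\mu)$ is the orthogonal sum of the spaces $\pi^K$, where $\pi$ runs over the automorphic representations of $G$ with trivial archimedean component. The one-dimensional ones are the characters $\eta\circ\nrd$ with $\eta^2=1$. The others correspond to distinct newforms of weight two and trivial character by the Jacquet--Langlands correspondence, and their local components are tempered.

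\begin{lem}\label{lemlevel}
We have $h\ll N^{1+\eps}$. If $\pi$ is infinite-dimensional and $\pi^K\ne0$, then the corresponding newform $f$ belongs to $\cF$.
\end{lem}

\begin{proof}
The set $X$ is a quotient of the class set of the order $R$ in Lemma \ref{lemorder}. By Eichler's mass formula, the mass of $R$ is $O(N\prod_{p\mid N}(1+1/p))$. Each ideal class contributes at least $1/12$ to the mass, which gives the first assertion.

Regard a nonzero $\varphi\in\pi^K$ as a function on the class set of $R$. The entries of the Brandt matrices $T(m)$ are coefficients of theta series of quaternary forms that agree locally, up to a unit, with the norm form of $R$. Hence the numbers $\langle T(m)\varphi,\varphi\rangle$ are the coefficients of a modular form of weight two on $\Gamma_0(M)$. For $(m,M)=1$ they equal $\|\varphi\|^2\sqrt m\,\lambda_f(m)$. By the theory of newforms, the level of $f$ divides $M$.
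\end{proof}

\section{Classes that miss a given integer}

In this section we fix an admissible integer $n$ and a vector $v\in V$ with $Q(v)=n$. Put $x=v\omega$ and $E=\q(x)\simeq\q(\sqrt{-Dn})$. The stabilizer of $v$ in $G$ is the torus $T$ with $T(\q)=E^\times/\q^\times$.

For a prime $p$, let $\fo$ be the maximal order of $E_p$ and put $\fo_k=\z_p+p^k\fo$. We normalize the Haar measure on $T(\q_p)$ so that the image of $\fo^\times$ has volume one. For an infinite-dimensional $\pi$ as above and a smooth vector $\psi\in\pi_p$, put
$$
I_p(\psi)=\int_{T(\q_p)}\langle\pi_p(t)\psi,\psi\rangle\,dt.
$$
The integral converges absolutely and defines a positive semidefinite Hermitian form. This form has rank at most one, by the uniqueness of $T(\q_p)$-invariant functionals \cite{Wal}. Its trace on a finite-dimensional subspace is therefore its largest value on a unit vector of that subspace.

\begin{lem}\label{lemlocal}
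Let $\delta=\ord_pD$ and $\kappa=\lfloor\frac12\ord_pn\rfloor$. Put $\theta_p=\min(1,p^{5\delta-\kappa})$ if $L_p$ is isotropic, and $\theta_p=1$ otherwise. There are elements $g_p\in G(\q_p)$, independent of $\pi$ and equal to $1$ for almost all $p$, such that $v\in g_pL_p$ and
$$
I_p(\psi)\ll(1+\ord_p(Dn))^2\,\theta_p
$$
for every unit vector $\psi\in\pi_p$ fixed by $g_pK_pg_p^{-1}$.
\end{lem}

\begin{proof}
By Witt's theorem, there is a $g\in G(\q_p)$ with $v\in gL_p$, and we may take $g=1$ for almost all $p$. When $B_p$ is split, choose a maximal order $\cM\supset\cO_p$ and put $\cM'=g\cM g^{-1}$. Then $x\in\cM'$. Since $[\cM:\cO_p]=p^\delta$, a vector fixed by $gK_pg^{-1}$ is fixed by $(\z_p+p^\delta\cM')^\times$.

First, we show that for every such $g$ and every unit vector $\psi$ fixed by $gK_pg^{-1}$,
\begin{equation}\label{eqlocal}
I_p(\psi)\ll1+\ord_p(Dn).
\end{equation}
If $E_p$ is a field, this is clear because $T(\q_p)$ has volume at most two. Suppose that $E_p$ is split, so that $B_p$ is split. We have $\cM'\cap E_p=\fo_k$ with $2k\le\ord_p(4Dn)$. Write $\cM'=\operatorname{End}(\Lambda)$ and put $\cM_0=\operatorname{End}(\fo\Lambda)$. From $p^k\fo\Lambda\subset\Lambda\subset\fo\Lambda$ we get $p^k\cM_0\subset\cM'$. So $\psi$ is fixed by $1+p^r\cM_0$, where $r=\delta+k+1$.

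Choose a basis in which $\cM_0=M_2(\z_p)$ and $E_p$ is diagonal. Averaging $\psi$ over $\fo^\times$ preserves $I_p(\psi)$ and does not increase the norm. After a further translation by an element of $T(\q_p)$, we may assume that $\|\psi\|\le1$ and that $\psi$ is fixed by the usual group $K_0(p^{2r})$. By \cite{Ca},
$$
\psi=\sum_{j=0}^{2r}c_j\,\pi_p(\operatorname{diag}(p^{-j},1))\,W,
$$
where $W$ is the newvector. We work in the Kirillov model, with the inner product of $L^2(\q_p^\times)$ and $W(1)=1$. Then $W$ is invariant under $\z_p^\times$, and
$$
F(z):=\sum_{l}W(p^l)z^l=(1-\alpha p^{-1/2}z)^{-1}(1-\beta p^{-1/2}z)^{-1}
$$
with $|\alpha|,|\beta|\le1$. On the unit circle, $|F|$ is bounded above and below by positive absolute constants. The generating function of $\psi$ is $F(z)\sum_jc_jz^j$. Thus $\sum_j|c_j|^2\ll1$ by Parseval's identity, and
$$
I_p(\psi)=\Big|F(1)\sum_jc_j\Big|^2\ll2r+1.
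$$
This proves \eqref{eqlocal}, and with it the lemma if $L_p$ is anisotropic or $\kappa\le2\delta$.

Next, suppose that $L_p$ is isotropic and that $k:=\kappa-2\delta$ is positive. We now choose $g$ so that $\cM'\cap E_p=\fo_k$. The norm form has discriminant $D^4$ on $L_p\omega$ and unit discriminant on $\cM^0$. Hence $[\cM^0:L_p\omega]=p^{2\delta}$. Since $x\in p^\kappa\fo\subset p^{2\delta}\cM'$, it follows that $v\in gL_p$. In particular, \eqref{eqlocal} holds for this $g$.

The stabilizer of $\psi$ in $\cM'^\times$ has index at most $p^{3\delta}$. So the decay of tempered matrix coefficients \cite{CHH} gives
$$
|\langle\pi_p(\gamma)\psi,\psi\rangle|\le p^{3\delta}(\ell+1)p^{-\ell/2}
$$
for $\gamma\in\cM'\setminus p\cM'$ with $\ord_p\nrd(\gamma)=\ell$. Represent an element of $T(\q_p)$ by $t\in\fo\setminus p\fo$, and let $j\ge0$ be minimal with $p^jt\in\fo_k$. The bound applies to $\gamma=p^jt$, with $\ell=2j+\ord_p\nrd(t)$. If $j<k$, then $t\in\fo_{k-j}^\times$, and these elements have volume at most $2p^{j-k}$. Otherwise $j=k$, and the elements with a given value of $\ord_p\nrd(t)$ have volume at most two. Therefore
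$$
I_p(\psi)\ll p^{3\delta-k}\Big(\sum_{j<k}(2j+1)+\sum_{i\ge0}(2k+i+1)p^{-i/2}\Big)\ll(k+1)^2p^{5\delta-\kappa}.
$$
Together with \eqref{eqlocal}, this gives the lemma.
\end{proof}

There is a unique factorization
\begin{equation}\label{eqfactor}
n=e\,u\,w^2y^2
\end{equation}
in which $eu$ is squarefree, $e\mid2D$, $(u,2D)=1$, $w\mid D^\infty$ and $(y,D)=1$. Let $s$ be the squarefree part of $De$. Then $s\mid M$, $(u,M)=1$ and $E\simeq\q(\sqrt{-su})$. We denote the primitive quadratic character of this field by $\chi_{-su}$ and put
$$
\mathcal S(s,u)=\sum_{f\in\cF}L(\tfrac12,f)\,L(\tfrac12,f\otimes\chi_{-su}).
$$
Every central value in this sum is nonnegative by \cite{Gu}.

\begin{prop}\label{propvariance}
For every admissible $n$, we have
$$
\frac{\nu(n)}h\ll(Nn)^\eps\min\Big(1,\frac{ND^5}{w}\Big)\frac{\mathcal S(s,u)}{y\sqrt{su}}.
$$
\end{prop}

\begin{proof}
Let $g=(g_p)$ be given by Lemma \ref{lemlocal}, and write $\chi=\chi_{-su}$. Push the invariant probability measure on $T(\q)\backslash T(\Af)$ forward to $X$ by $t\mapsto tg$. Let $\rho$ be the density of the result with respect to $\mu$. Every lattice $tgL$ contains $tv=v$. Hence $\rho$ vanishes at each class that does not represent $n$, and
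\begin{equation}\label{eqparseval}
\frac{\nu(n)}{24h}\le\|\rho-1\|^2=\sum_\varphi|P(\varphi)|^2,\qquad P(\varphi)=\int_{T(\q)\backslash T(\Af)}\varphi(tg)\,dt.
\end{equation}
Here $\varphi$ runs over orthonormal bases of the spaces $\pi^K$ with $\pi$ nontrivial.

If $\gen(L)$ is a single spinor genus, no nontrivial character $\eta\circ\nrd$ occurs. In general, such a character has $P(\eta\circ\nrd)=0$ unless $\eta=\chi$. Moreover, $\eta$ is unramified at every $p\nmid D$, because $\nrd(\cO_p^\times)=\z_p^\times$. If there is more than one spinor genus, admissibility forces $\chi$ to ramify at some $p\nmid D$. So characters contribute nothing to \eqref{eqparseval}.

Now let $\pi$ correspond to a newform $f$, which lies in $\cF$ by Lemma \ref{lemlevel}. Let $\varphi=\otimes\varphi_p$ be a product of unit vectors. Waldspurger's formula (see \cite{Wal} and \cite[Theorem 1.4]{YZZ}) states that
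$$
|P(\varphi)|^2=c\,\frac{L(\frac12,f)L(\frac12,f\otimes\chi)}{\sqrt{|d_E|}\,L(1,\chi)^2L(1,\Ad f)}\prod_p\xi_p\,I_p(\pi_p(g_p)\varphi_p),
$$
where $c$ is an absolute constant, $d_E$ is the discriminant of $E$, and
$$
\xi_p=\frac{L_p(1,\chi)L_p(1,\Ad f)}{\zeta_p(2)L_p(\frac12,f)L_p(\frac12,f\otimes\chi)}\ll1.
$$
The factor at $p$ in the product equals one when $p\nmid2Dn$. We have $L(1,\chi)\gg|d_E|^{-\eps}$ by Siegel's theorem and $L(1,\Ad f)\gg M^{-\eps}$ by \cite{HL}.

Summing over a product basis of $\pi^K$ replaces each $I_p$ by its trace on the vectors fixed by $g_pK_pg_p^{-1}$. As $I_p$ has rank at most one, Lemma \ref{lemlocal} bounds this trace. Thus $\pi$ contributes
$$
\ll(Nn)^\eps\,\frac{L(\frac12,f)L(\frac12,f\otimes\chi)}{\sqrt{su}}\prod_p\theta_p
$$
to \eqref{eqparseval}. The product of the $\theta_p$ over $p\nmid D$ is $1/y$. The part of $w$ composed of anisotropic primes divides $N$, so the product over $p\mid D$ is at most $\min(1,ND^5/w)$. By nonnegativity we may extend the sum to all $f\in\cF$, and the proposition follows.
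\end{proof}

\section{Linear combinations of quadratic twists}

We use two large sieve inequalities. The first is Heath-Brown's \cite[Theorem 1]{HB}:
\begin{equation}\label{eqHB}
\sum_{u\le U}\Big|\sum_{l\le Z}a_l\Big(\frac lu\Big)\Big|^2\ll(UZ)^\eps(U+Z)\sum_{l\le Z}|a_l|^2,
\end{equation}
where $u$ and $l$ run over odd squarefree positive integers. The second follows from \cite[Theorem 2]{DI}, applied at each level dividing $M$, and the standard upper bound for the Petersson norm of a newform:
\begin{equation}\label{eqDI}
\sum_{f\in\cF}\Big|\sum_{m\le Y}a_m\lambda_f(m)\Big|^2\ll(MY)^\eps(M+Y)\sum_{m\le Y}|a_m|^2.
\end{equation}
In particular, $|\cF|\ll M^{1+\eps}$. Recall also that a newform $f$ of weight two, trivial character, level $C$ and root number $\epsilon_f$ satisfies
\begin{equation}\label{eqafe}
L(\tfrac12,f)=(1+\epsilon_f)\sum_{m\ge1}\frac{\lambda_f(m)}{\sqrt m}\exp\Big(-\frac{2\pi m}{\sqrt C}\Big).
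\end{equation}
In the rest of this section, $s$ is a squarefree divisor of $M$, and $u$ runs over squarefree positive integers prime to $M$.

\begin{prop}\label{propmean}
For $U\ge1$ and any complex numbers $c_f$, we have
$$
\sum_{u\le U}\Big|\sum_{f\in\cF}c_f\,L(\tfrac12,f\otimes\chi_{-su})\Big|^2\ll(MU)^{1+\eps}\sum_{f\in\cF}|c_f|^2.
$$
\end{prop}

\begin{proof}
Write $\|c\|^2=\sum_f|c_f|^2$. We first separate $f$ from $u$. Divide the integers $u$ into $O(M^\eps)$ classes according to the values of $(\frac{-1}u)$ and of $(\frac pu)$ for $p\mid M$. It suffices to treat one class. On it we have $\chi_{-su}=\chi'\cdot(\frac{\cdot}u)$, where $\chi'$ is a fixed real primitive character of conductor dividing $4s$.

Let $f'$ be the newform attached to $f\otimes\chi'$. Its level $C_f$ divides $16M^2$, and $\lambda_{f'}(m)=\lambda_f(m)\chi'(m)$ for $(m,M)=1$. Its twist by $(\frac\cdot u)$ is a newform of level $C_fu^2$ and root number $\sigma_f=\epsilon_{f'}(\frac{-C_f}u)$. Since $M$ is even, $\sigma_f$ is constant on our class.

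Apply \eqref{eqafe} to this twist, and write the summation variable as $rm$ with $r\mid M^\infty$ and $(m,M)=1$. Since $u\sqrt{C_f}\le4MU$, the terms with $m>Y:=(MU)^{1+\eps}$ contribute $O((MU)^{-10})$. In the remaining terms we apply Mellin inversion to the exponential. Up to an error $O((MU)^{-9}\|c\|)$, the linear combination in the proposition becomes
$$
\frac1{2\pi i}\int_{\operatorname{Re}z=\eps}\Gamma(z)u^z\sum_{\substack{m\le Y\\(m,M)=1}}\frac{\chi'(m)}{m^{1/2+z}}\Big(\frac mu\Big)\sum_{f\in\cF}c_f(z)\lambda_f(m)\,dz,
$$
where
$$
c_f(z)=c_f\,(1+\sigma_f)\Big(\frac{\sqrt{C_f}}{2\pi}\Big)^z\sum_{r\mid M^\infty}\frac{\lambda_{f'}(r)}{r^{1/2+z}}\Big(\frac ru\Big)\ll M^{2\eps}|c_f|.
$$
The numbers $c_f(z)$ do not depend on the element $u$ of our class. The function $\Gamma(z)$ is integrable on the line of integration. By Minkowski's inequality, it therefore suffices to prove
\begin{equation}\label{eqgoal}
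\Big(\sum_{u\le U}\Big|\sum_{m\le Y}\frac{\gamma_mb(m)}{\sqrt m}\Big(\frac mu\Big)\Big|^2\Big)^{1/2}\ll(MU)^{1/2+\eps}\|c\|
\end{equation}
for arbitrary $c_f$. Here $b(m)=\sum_fc_f\lambda_f(m)$, and the $\gamma_m$ are supported on odd integers and satisfy $|\gamma_m|\le1$.

Write $m=k^2l$ with $l$ squarefree. Fix $k$ and a dyadic range $Z\le l<2Z$, and let $\Sigma$ be the sum of $|b(k^2l)|^2$ over the $l$ in this range with $k^2l\le Y$. Cauchy's inequality in $f$ gives
$$
\Sigma\ll Y^\eps ZM\|c\|^2.
$$
On the other hand, extending the sum to all $m\le Y$ and using the dual form of \eqref{eqDI} gives
$$
\Sigma\ll Y^{1+\eps}\|c\|^2.
$$
We have $(\frac{k^2l}u)=(\frac lu)$ if $(k,u)=1$, and the symbol vanishes otherwise. So \eqref{eqHB} bounds the sum of squares over $u$ for this piece by
$$
\ll Y^\eps\,\frac{U+Z}{k^2Z}\,\Sigma\ll\frac{Y^\eps}{k^2}\,(UM+Y)\|c\|^2.
$$
Here we used the first estimate for $\Sigma$ with the term $U$, and the second with the term $Z$. Taking square roots and summing over $k\le\sqrt Y$ and the $O(\log Y)$ dyadic ranges gives \eqref{eqgoal}.
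\end{proof}

\begin{lem}\label{lemS}
For $U\ge1$, we have $\sum_{u\le U}\mathcal S(s,u)^2/u\ll N^2(NU)^\eps$.
\end{lem}

\begin{proof}
Applying \eqref{eqafe} and \eqref{eqDI} to the newforms of each level dividing $M$ gives
$$
\sum_{f\in\cF}L(\tfrac12,f)^2\ll M^{1+\eps}.
$$
Proposition \ref{propmean} with $c_f=L(\frac12,f)$ then gives $\sum_{u\le U}\mathcal S(s,u)^2\ll M^2U(MU)^\eps$. The lemma follows by partial summation.
\end{proof}

\section{Exceptions of ternary quadratic forms}

Let $D_*$ be the squarefree part of $D$, that is, the product of the primes $p$ with $\ord_pD$ odd. For a divisor $q$ of $D_*$ and $L'\in\gen(L)$, let $\cE_q(L')$ be the set of admissible integers prime to $q$ that are not represented by $L'$. The choice $q=1$ is allowed. Sums and unions over $L'$ and $L''$ below run over the classes in $\gen(L)$.

\begin{thm}\label{thmmain}
For every ternary lattice $L$ and every $q\mid D_*$, we have
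$$
\sum_{\substack{n\ \mathrm{admissible}\\(n,q)=1}}\nu(n)^2\ll\frac{h^2N^{2+\eps}}q.
$$
Consequently,
\begin{enumerate}[(i)]
\item $\big|\bigcup_{L'}\cE_q(L')\big|\ll N^{4+\eps}/q$;
\item $h^{-1}\sum_{L'}|\cE_q(L')|\ll N^{3+\eps}/q$;
\item $h^{-2}\sum_{L',L''}|\cE_q(L')\cap\cE_q(L'')|\ll N^{2+\eps}/q$.
\end{enumerate}
\end{thm}

\begin{proof}
Factor $n$ as in \eqref{eqfactor}. First, we show that only integers of polynomial size contribute. The letters $A_1,A_2,A_3$ denote absolute constants. The subconvexity bound of Blomer and Harcos \cite{BH}, whose exponent in the conductor of the character is $\frac38+\eps$, implies that
$$
L(\tfrac12,f\otimes\chi_{-su})\ll M^{A_1}(su)^{2/5}\qquad(f\in\cF).
$$
If $\nu(n)\ge1$, then Lemma \ref{lemlevel} and Proposition \ref{propvariance} give
$$
wyu^{1/10}\ll N^{A_2}n^{1/20}.
$$
The left side is at least $(n/2D)^{1/10}$. Hence $n\le U$ for some $U\ll N^{A_3}$.

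Next, if $(n,q)=1$, then $(e,q)=1$, and so $q\mid s$. There are $O(N^\eps)$ choices for $e$. The number of $w\le U$ with $w\mid D^\infty$ is at most $U^\eps\prod_{p\mid D}(1-p^{-\eps})^{-1}$, so there are also $O(N^\eps)$ choices for $w$. Proposition \ref{propvariance} and Lemma \ref{lemS} now give
$$
\sum_{\substack{n\ \mathrm{admissible}\\(n,q)=1}}\frac{\nu(n)^2}{h^2}\ll\frac{N^\eps}q\sum_{e,w}\sum_{y\ge1}\frac1{y^2}\sum_{u\le U}\frac{\mathcal S(s,u)^2}u\ll\frac{N^{2+\eps}}q.
$$
The left side is exactly the quantity in (iii). Both the cardinality in (i) and the sum $\sum_{L'}|\cE_q(L')|=\sum\nu(n)$ are at most $\sum\nu(n)^2$, because $\nu(n)$ is an integer. Thus (i) and (ii) follow from $h\ll N^{1+\eps}$.
\end{proof}

Suppose that $D$ is squarefree. Then each $\cO_p$ is hereditary, so $\nrd(\cO_p^\times)=\z_p^\times$ and $\gen(L)$ is a single spinor genus. For $p\nmid D$, the lattice $L_p$ contains the form $xy$ and represents all of $\z_p$. For $p\mid D$, it contains a binary form that is nondegenerate modulo $p$, and so represents all units. Therefore every positive integer prime to $D$ is admissible.

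\begin{thm}\label{thmsquarefree}
Let $D$ be squarefree and sufficiently large in terms of $\eps$. Then
$$
h^2D^{1-\eps}\le\sum_{(n,D)=1}\nu(n)^2\le h^2D^{1+\eps}.
$$
Apart from $O(D^{3+\eps})$ integers, every positive integer prime to $D$ is represented by every class in $\gen(L)$. Moreover, all but $O(hD^{-\eps})$ classes have at most $D^{2+\eps}$ exceptions prime to $D$.
\end{thm}

\begin{proof}
The upper bounds follow from Theorem \ref{thmmain} with $q=D$ and $N\le4D$, using Markov's inequality for the last assertion.

For the lower bound, let $n\le D$ be a prime not dividing $2D$. By Siegel's formula, the weighted mean number of representations of $n$ by the genus is
$$
r(n,\gen(L))=4\pi\sqrt{n/D}\,\prod_p\alpha_p,
$$
where the $\alpha_p$ are the local densities. We have $\alpha_p=1+(\frac{-Dn}p)p^{-1}$ for $p\nmid2Dn$. The other densities are bounded by an absolute constant, since $Dn$ is squarefree. Hence $r(n,\gen(L))\ll D^{\eps/8}\sqrt{n/D}$.

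Every class has mass at least $1/(24h)$, so at most $24h\,r(n,\gen(L))$ classes represent $n$. For large $D$, it follows that $\nu(n)\ge h/2$ for every prime $n\le D^{1-\eps/2}$ not dividing $2D$. There are more than $4D^{1-\eps}$ such primes, and the lower bound follows.
\end{proof}

\begin{rmk}
Let $D$ be squarefree and $(n,D)=1$. Under the Lindel\"of hypothesis, Proposition \ref{propvariance} gives $\nu(n)/h\ll(Dn)^\eps\sqrt{D/n}$, and hence $\nu(n)=0$ for $n\gg D^{3+\eps}$. Summing this conditional estimate yields the same exponents $3$, $2$ and $1$ as parts (i), (ii) and (iii) of Theorem \ref{thmmain} with $q=D$.
\end{rmk}

We now return to arithmetic progressions.

\begin{thm}\label{thmap}
\begin{enumerate}[(i)]
\item Let $d$ be divisible by every prime divisor of $D$. Consider the integers $0<a<d$ that are prime to $d$, are not squares modulo $d$, and for which $\gen(L)$ represents an element of $S_{d,a}$. Then $L$ is $S_{d,a}$-regular for all but $O(N^{4+\eps}/D_*)$ of them, uniformly in $d$. Squares modulo $d$ may be included if $\gen(L)$ is a single spinor genus.
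\item For every prime $p$, there is a ternary form of discriminant $p$ that represents all but $O(p^{2+\eps})$ of the positive integers prime to $p$.
\item Suppose that $d$ has at least three prime factors, counted with multiplicity. Then there is a ternary form that represents every element of $S_{d,a}$ for all but $O(d^{2/3+\eps})$ of the integers $0<a<d$ prime to $d$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Every element of $S_{d,a}$ is prime to $D$, so its squarefree part divides $D$ only if it is a square. Hence every exception in $S_{d,a}$ is admissible and lies in $\cE_{D_*}(L)$. The progressions are disjoint, and Theorem \ref{thmmain}(i) applies.

\noindent(ii) A maximal order in the quaternion algebra ramified at $p$ and $\infty$ is the even Clifford algebra of a positive definite ternary lattice with $D=p$; see \cite[Chapter 22]{V}. Every positive integer prime to $p$ is admissible for its genus. By Theorem \ref{thmmain}(ii) with $q=p$, some class $L'$ in this genus satisfies $|\cE_p(L')|\ll p^{2+\eps}$.

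\noindent(iii) Apply (ii) to the least prime factor $p$ of $d$, which is at most $d^{1/3}$. Each exception lies in only one of the progressions.
\end{proof}

\begin{rmk}
Part (iii) contrasts with the scarcity that Hejda and Kala predict for prime moduli. For $p\equiv5,7\pmod 8$, they showed in \cite{HK} that the number of positive integers prime to $p$ not represented by $x^2+2y^2+pz^2$ is finite, and is $\gg p\log p$ for large $p$. This form has $D=N=8p$, is anisotropic only at $p$, and its genus is a single spinor genus. So Theorem \ref{thmmain}(i) with $q=p$ shows that this number is $O(p^{3+\eps})$.
\end{rmk}

\begin{rmk}
Let $p$ be an odd prime, and let $-d$ be a negative fundamental discriminant in which $p$ is inert. The elliptic curves with complex multiplication of discriminant $-d$ reduce onto all supersingular curves in characteristic $p$ exactly when $d$ is represented by every lattice $(\z+2\mathcal R)^0$, where $\mathcal R$ is a maximal order of the quaternion algebra ramified at $p$ and $\infty$; see \cite{EOY}. These lattices form a genus of level $4p$ consisting of one spinor genus, and $d$ is admissible for it. By Theorem \ref{thmmain}(i), surjectivity fails for only $O(p^{4+\eps})$ such discriminants in total. This matches the count given by the Lindel\"of threshold $d\gg p^{4+\eps}$.
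\end{rmk}

\end{document}
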